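\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\DeclareMathOperator{\ptt}{Part}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Decoupling without loss for convex curves]{$\ell^2$ Decoupling in $\R^2$ without loss for arbitrary convex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every partition of a convex graph into $N$ arcs, we prove $\ell^2$ decoupling with no loss for $2\le p<6$ and with loss $O(\log N)$ at $p=6$. The constants depend neither on the curve nor on the partition. In particular, for $p<6$ the factor $\delta^{-\ep}$ can be removed for curves whose curvature vanishes to finite order. We also show that any $N$ points on a strictly convex curve have three-fold additive energy $O(N^3\log N)$, which is sharp.
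\end{abstract}

\maketitle

\section{Introduction}

For a curve $\gamma=(\varphi_1,\varphi_2):[0,1]\to\R^2$, an interval $\Delta\subset[0,1]$ and $g\in L^1([0,1])$, put
$$
E_\Delta g(x)=\int_\Delta g(t)\,e(x\cdot\gamma(t))\,dt,\qquad e(z)=e^{2\pi iz}.
$$
To an axis-parallel rectangle $R$ with center $(c_1,c_2)$ and size $R_1\times R_2$ we attach the weight
$$
\omega_R(x)=\Big(1+\Big|\Big(\frac{x_1-c_1}{R_1},\frac{x_2-c_2}{R_2}\Big)\Big|\Big)^{-200}.
$$
We are interested in the size of the constant $\mathcal K$ in the decoupling inequality
\begin{equation}\label{dec}
\|E_{[0,1]}g\|_{L^p(\omega_R)}\le \mathcal K\Bigg(\sum_{\Delta\in\ptt_{\delta^{1/2}}([0,1])}\|E_\Delta g\|_{L^p(\omega_R)}^2\Bigg)^{1/2}
\end{equation}
when the curvature of $\gamma$ may vanish, blow up or fail to exist. Here $\delta^{-1/2}$ is an integer, and $\ptt_{\delta^{1/2}}([0,1])$ is the partition into intervals of length $\delta^{1/2}$.

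Bourgain and Demeter \cite{BD} obtained $\mathcal K=C_\ep\delta^{-\ep}$ for $2\le p\le6$ when the curvature does not vanish. Biswas, Gilula, Li, Schwend and Xi \cite{BGLSX} allowed it to vanish or blow up to finite order at finitely many points, under a H\"older condition near those points. Estimates with the same loss were proved uniformly for polynomials of bounded degree by Yang \cite{Yang}, and uniformly for convex curves by Roy \cite{Roy}. Cushman, Demeter and Wu \cite{CDW2} obtained the bound $C_\ep N^\ep$ for any partition of the parabola into $N$ arcs, and noted that their proof extends to strictly convex curves.

More is known for the parabola with equal intervals. Guth, Maldague and Wang \cite{GMW} reduced the loss to a power of $\log\delta^{-1}$. The sharp discrete restriction estimate was then proved by Deng, Fan, Guo, Guo and Luo \cite{DFGGL} and by Li and Yung \cite{LY}, using non-Archimedean methods. Very recently Du \cite{Du} proved decoupling for the real parabola with no loss for $p<6$ and with loss $O(\log\delta^{-1})$ at $p=6$. His proof uses the algebraic structure of the parabola. For general convex curves we know of no earlier bound by any power of a logarithm.

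We show that Du's bounds hold for every convex curve and every partition. For the model curves of \cite{BGLSX} the result reads as follows.

\begin{theorem}\label{model}
Let $\gamma(t)=(t,t^{1+\nu})$ with $\nu>0$, and let $r=\max\{1+\nu,2\}$. If $R_1\ge\delta^{-1}$ and $R_2\ge\delta^{-r/2}$, then \eqref{dec} holds with $\mathcal K=C_\nu/(6-p)$ for $2\le p<6$, and with $\mathcal K=C_\nu\log(2/\delta)$ for $p=6$. The same is true with $L^p(\R^2)$ in place of $L^p(\omega_R)$.
\end{theorem}

A general convex curve has no preferred scale, so we give each arc its own frequency box. By the \emph{spectrum} of a function we mean the support of its Fourier transform.

\begin{definition}\label{def}
Let $\varphi$ be convex and Lipschitz on a compact interval $I_0$, and let $\gamma(t)=(t,\varphi(t))$. For $I=[a,b]\subset I_0$ with $a<b$, define the \emph{slope interval} and the \emph{cone} of $I$ by
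$$
S_I=[\varphi'(a+),\varphi'(b-)],\qquad \Gamma_I=\{(u,su):u\ge0,\ s\in S_I\},
$$
and the \emph{tangent parallelogram} of $I$ by
$$
P_I=(\gamma(a)+\Gamma_I)\cap(\gamma(b)-\Gamma_I).
$$
Let $\kappa(I)$ be the largest vertical distance between the arc $\gamma(I)$ and its chord.
\end{definition}

Thus $P_I$ contains the arc, and its sides are parallel to the tangents at the two ends. On the parabola it is comparable to the usual $|I|\times|I|^2$ box. Our bounds are expressed through
$$
D_p(N)=\sum_{0\le k\le\log_2N}2^{k(\frac12-\frac3p)}\le
\begin{cases}
C/(6-p),&2\le p<6,\\
1+\log_2N,&p=6,\\
C_pN^{\frac12-\frac3p},&p>6.
\end{cases}
$$

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $\varphi$ be as in Definition \ref{def}, let $I_1,\dots,I_N\subset I_0$ be intervals with disjoint interiors, and let $2\le p<\infty$. If $f_n\in L^p(\R^2)$ has spectrum in $P_{I_n}$ for each $n$, then
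$$
\Big\|\sum_{n=1}^Nf_n\Big\|_p\le C\,D_p(N)\Big(\sum_{n=1}^N\|f_n\|_p^2\Big)^{1/2}.
$$
\end{theorem}

For every $p\ne6$ the dependence on $N$ is optimal, as the parabola shows. At $p=6$ a factor $(\log N)^{1/6}$ is necessary \cite{B93}. We do not determine the correct power of the logarithm there, and for the parabola with equal intervals our bound is the same as Du's.

The theorem gives decoupling for neighborhoods of the curve, and local estimates for the extension operator.

\begin{corollary}\label{local}
Let $\varphi$ be as in Definition \ref{def}, and let $I_1,\dots,I_N$ be a partition of $I_0$, ordered from left to right. Let $\delta_1\ge0$, $\delta_2>0$ and $M\ge1$ be such that every union $J$ of $M$ consecutive intervals satisfies
\begin{equation}\label{cond}
|J|\ge\delta_1,\qquad \kappa(J)\ge\delta_2+\delta_1\max_{s\in S_J}|s|.
\end{equation}
If $2\le p<\infty$ and $f_n\in L^p(\R^2)$ has spectrum in $\gamma(I_n)+[-\delta_1,\delta_1]\times[-\delta_2,\delta_2]$, then
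$$
\Big\|\sum_nf_n\Big\|_p\le CM^{1/2}D_p(N)\Big(\sum_n\|f_n\|_p^2\Big)^{1/2}.
$$
Moreover, if $R_1\delta_1\ge1$ and $R_2\delta_2\ge1$, then for all $g\in L^1(I_0)$,
$$
\|E_{I_0}g\|_{L^p(\omega_R)}\le CM^{1/2}D_p(N)\Big(\sum_n\|E_{I_n}g\|_{L^p(\omega_R)}^2\Big)^{1/2}.
$$
In both estimates $C$ is absolute.
\end{corollary}

For example, cut $I_0$ so that $\kappa(I_n)=\delta$ for all intervals but the last. Then \eqref{cond} holds with $\delta_1=0$, $\delta_2=\delta$ and $M=2$. So for $p<6$ the vertical $\delta$-neighborhood of any convex graph decouples into its flat pieces with no loss. This is the setting of \cite{Roy}, with a slightly different choice of intervals, and it includes curves of infinite type. Applied to the parabola, the corollary replaces $N^\ep$ by $\log(2N)$ in \cite[Theorem 1.5]{CDW2}. For curves of finite type it gives the next statement, which needs no H\"older condition.

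\begin{corollary}\label{general}
Let $\gamma=(\varphi_1,\varphi_2)$ be a regular $C^1$ curve on $[0,1]$ which is $C^2$ outside a finite nonempty set $Z$. Suppose that, for some $r\ge2$ and $c>0$,
\begin{equation}\label{type}
|\varphi_1'\varphi_2''-\varphi_2'\varphi_1''|(t)\ge c\dist(t,Z)^{r-2},\qquad t\in[0,1]\setminus Z.
\end{equation}
Then \eqref{dec} holds with $\mathcal K=C_\gamma D_p(\delta^{-1/2})$ for all $2\le p<\infty$ and all squares $R$ of side at least $\delta^{-r/2}$.
\end{corollary}

This covers every real-analytic regular curve that is not contained in a line. Remark \ref{rect} explains why we use squares here, rather than the rectangles of \cite[Theorem 1.3]{BGLSX}.

For exponential sums we do obtain the sharp factor $(\log N)^{1/6}$ at $p=6$; see Theorem \ref{discrete}. In particular, any $N\ge2$ points on a strictly convex graph have three-fold additive energy $O(N^3\log N)$. The previous bound in this generality was $C_\ep N^{3+\ep}$, due to Cushman, Demeter and Wu \cite{CDW1}. For parabolas and circles see \cite{DFGGL,LY,XZ,Du}.

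The main step is a weak $L^6$ estimate, of the form proved for the parabola in \cite[Theorem 1.2]{Du}. Several ingredients of its proof come from earlier work. Comparing a coarse square function with a fine one is the high-low idea of \cite{GMW}, and a local bilinear estimate on stopping squares is used in \cite{Du}. Orthogonality of sectors serves as a substitute for rescaling in \cite{CDW2}. Our separation of short and long arcs resembles the multi-frequency Calder\'on--Zygmund decomposition of Nazarov, Oberlin and Thiele \cite{NOT}, and the passage from bilinear to linear estimates follows Bourgain and Guth \cite{BG}. The new point is that a single coarse partition suffices, if it is chosen according to the height of the level set and the sizes $\|f_n\|_\infty$. No pruning of wave packets is then needed, and the curve enters only through the ordering of its slopes.

Section 2 contains the weak $L^6$ estimate. In Section 3 we deduce Theorem \ref{main} with the help of an interpolation theorem of Kislyakov and Xu \cite{KX}, and then prove the remaining statements.

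\medskip
{\bf Notation.}

$X\lesssim Y$ means $X\le CY$ with $C$ absolute, and subscripts indicate any further dependence. $X\approx Y$ means $X\lesssim Y\lesssim X$.

Weights: Fix a nonzero Schwartz function $\eta\ge0$ with spectrum in $\{|\xi|\le1/2\}$. For $0<s\le100$ put $w_s=(1+|\cdot|)^{-s}*\eta$. Then $w_s(x)\approx(1+|x|)^{-s}$, and $w_s$ has spectrum in $\{|\xi|\le1/2\}$.

\section{Proof of the weak $L^6$ estimate}

Let $\varphi$ and $I_1,\dots,I_N$ be as in Theorem \ref{main}, with the intervals ordered from left to right.

\begin{proposition}\label{weak}
Let $f_n\in L^2(\R^2)$ have spectrum in $P_{I_n}$, and put
$$
f=\sum_nf_n,\qquad A=\sum_n\|f_n\|_\infty^2,\qquad B=\sum_n\|f_n\|_2^2.
$$
Then $|\{|f|>\alpha\}|\lesssim\alpha^{-6}A^2B$ for every $\alpha>0$.
\end{proposition}

The $f_n$ are bounded and continuous, since their spectra are compact. We discard those that vanish identically. Then every $P_{I_n}$ has positive area, so every $S_{I_n}$ has positive length.

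If $t\le t'$ lie in an interval $J$, then $\gamma(t')-\gamma(t)\in\Gamma_J$. Also $\Gamma_J$ is closed under addition, and it contains $\Gamma_I$ whenever $I\subset J$. Therefore
\begin{equation}\label{geom}
P_I\subset P_J,\qquad P_{I'}-P_I\subset\Gamma_J
\end{equation}
whenever $I\subset J$, and $I'\subset J$ lies to the right of $I$.

For a set $\sigma$ of indices, let $I_\sigma$ be the smallest interval containing all $I_n$ with $n\in\sigma$. Write $S_\sigma,\Gamma_\sigma,P_\sigma$ for the objects attached to $I_\sigma$, and let $f_\sigma,A_\sigma,B_\sigma$ be the sums in the proposition restricted to $n\in\sigma$. By \eqref{geom}, $f_\sigma$ has spectrum in $P_\sigma$. Since $P_I\subset I\times\R$, we have $\|f_\sigma\|_2^2=B_\sigma$. The real function
$$
h_\sigma=|f_\sigma|^2-\sum_{n\in\sigma}|f_n|^2=\sum_{\substack{n,m\in\sigma\\ n\ne m}}f_n\overline{f_m}
$$
belongs to $L^1\cap L^\infty$, has spectrum in $\Gamma_\sigma\cup(-\Gamma_\sigma)$ by \eqref{geom}, and satisfies
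\begin{equation}\label{h}
h_\sigma\le|f_\sigma|^2\le h_\sigma+A_\sigma.
\end{equation}
Write $\sigma<\sigma'$ if every element of $\sigma$ is less than every element of $\sigma'$. In that case $S_\sigma$ and $S_{\sigma'}$ share at most one point, so the two double cones meet in a null set. By Plancherel,
\begin{equation}\label{orth}
\int h_\sigma h_{\sigma'}=0\qquad\text{if }\sigma<\sigma'.
\end{equation}

We begin with a substitute for the classical $L^4$ biorthogonality argument \cite{Fef}.

\begin{lemma}\label{L4}
For every $\sigma$ we have $\|f_\sigma\|_4^4\lesssim A_\sigma B_\sigma$.
\end{lemma}

\begin{proof}
We prove the bound $C_0A_\sigma B_\sigma$ by induction on $\#\sigma$, the empty set being trivial. Split $\sigma$ into $\sigma'<\{m\}<\sigma''$ with $A_{\sigma'},A_{\sigma''}\le A_\sigma/2$, where $\sigma'$ and $\sigma''$ may be empty. Expanding $h_{\sigma'}h_{\sigma''}$ gives
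$$
|f_{\sigma'}f_{\sigma''}|^2\le h_{\sigma'}h_{\sigma''}+A_{\sigma'}|f_{\sigma''}|^2+A_{\sigma''}|f_{\sigma'}|^2.
$$
So \eqref{orth} implies $\|f_{\sigma'}f_{\sigma''}\|_2^2+\|f_m\|_4^4\le A_\sigma B_\sigma$. For complex numbers $x,y,z$ we have
$$
|x+y+z|^4\le\tfrac32(|x|^4+|y|^4)+C(|xy|^2+|z|^4),
$$
as one sees by assuming $|y|\le|x|$ and using $|y|^4\le|xy|^2$. The induction hypothesis now gives $\|f_\sigma\|_4^4\le(\frac34C_0+C)A_\sigma B_\sigma$. Take $C_0=4C$.
\end{proof}

\begin{lemma}\label{blocks}
Let $K\ge1$. Every nonempty $\sigma$ can be partitioned into at most $3K$ sets $\tau_1<\tau_2<\cdots$, called blocks, such that each block $\tau$ is a singleton or has $A_\tau\le A_\sigma/K$. For this partition,
$$
\Big\|\sum_\tau h_\tau\Big\|_2^2\lesssim\frac{A_\sigma B_\sigma}{K}.
$$
\end{lemma}

\begin{proof}
Cut $(0,A_\sigma]$ into consecutive half-open intervals of lengths $\|f_n\|_\infty^2$, $n\in\sigma$. Mark $n$ if its interval contains a multiple of $A_\sigma/K$. At most $K$ indices are marked. As blocks take the marked singletons and the maximal runs of unmarked indices.

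If $\tau$ is a singleton, then $h_\tau=0$. Otherwise Lemma \ref{L4} gives
$$
\|h_\tau\|_2^2\lesssim\|f_\tau\|_4^4+A_\tau B_\tau\lesssim A_\sigma B_\tau/K.
$$
Sum over $\tau$ using \eqref{orth}.
\end{proof}

Call a pair of nonempty sets $\sigma_1<\sigma_2$ \emph{transversal} if
$$
\dist(S_{\sigma_1},S_{\sigma_2})\ge\min\{|S_{\sigma_1}|,|S_{\sigma_2}|\}.
$$
The following lemma is the heart of the paper.

\begin{lemma}\label{bilinear}
If $\sigma_1<\sigma_2$ is transversal and $\alpha>0$, then the set
$$
U=\{|f_{\sigma_1}|>\alpha\}\cap\{|f_{\sigma_2}|>\alpha\}
$$
satisfies $|U|\lesssim\alpha^{-6}A^2B$.
\end{lemma}

\begin{proof}
By homogeneity assume $A=1$. Put $K=(\alpha/C_1)^2$, where $C_1$ is a large absolute constant to be chosen in Step 3. The implicit constants in Steps 1--3 do not depend on $C_1$. If $K<1$, then Chebyshev's inequality gives $|U|\le\alpha^{-2}B\le C_1^4\alpha^{-6}B$. So assume $K\ge1$, and let $\mathcal T_i$ be the partition of $\sigma_i$ given by Lemma \ref{blocks}.

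\medskip
\emph{Step 1: a change of variables.} Write $S_{\sigma_1}=[s_1,s_2]$ and $S_{\sigma_2}=[s_3,s_4]$, so that $s_1<s_2<s_3<s_4$. For $\lambda>0$ the invertible map
$$
T(u,v)=\big(\lambda(s_4u-v),\,v-s_1u\big)
$$
sends $(1,s)$, for $s_1\le s\le s_4$, to a vector in the first quadrant with slope
$$
\mu(s)=\frac{s-s_1}{\lambda(s_4-s)}\in[0,\infty].
$$
Choose $\lambda$ so that $\mu(s_2)=1$. By transversality,
$$
\mu(s_3)=\Big(1+\frac{s_3-s_2}{s_2-s_1}\Big)\Big(1+\frac{s_3-s_2}{s_4-s_3}\Big)\ge2.
$$
Since $\mu$ is increasing,
$$
T\Gamma_{\sigma_1}=V_1:=\{0\le v\le u\},\qquad T\Gamma_{\sigma_2}\subset V_2:=\{0\le2u\le v\}.
$$
Replace each $f_n$ by $f_n\circ T^{t}$. This applies $T$ to all spectra, preserves the norms $\|f_n\|_\infty$, and multiplies all integrals by the same factor. So the desired estimate and the conclusion of Lemma \ref{blocks} are unaffected.

Let $\tau\in\mathcal T_i$ and $I_\tau=[a,b]$. The spectrum of $f_\tau$ now lies in the axis-parallel rectangle with lower left corner $T\gamma(a)$ and upper right corner $T\gamma(b)$. Let $J_\tau$ be the image of this rectangle under $(u,v)\mapsto u+v$. The rectangle has diameter at most $|J_\tau|$. Both coordinates of $T\gamma$ are nondecreasing on $I_{\sigma_i}$. Hence the intervals $J_\tau$, $\tau\in\mathcal T_i$, have disjoint interiors and occur in the same order as the blocks.

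\medskip
\emph{Step 2: Whitney squares.} Put
$$
G=\sum_{\tau\in\mathcal T_1\cup\mathcal T_2}|f_\tau|^2,\qquad H=\sum_{\tau\in\mathcal T_1\cup\mathcal T_2}h_\tau.
$$
By \eqref{h}, $G\le H+1$. Let $\mathcal M$ be the uncentered Hardy--Littlewood maximal operator. By Lemma \ref{blocks}, the open set $\Omega=\{\mathcal MH>1\}$ satisfies
\begin{equation}\label{Omega}
|\Omega|\lesssim\|H\|_2^2\lesssim B/K.
\end{equation}
Outside $\Omega$ we have $G\le\mathcal MG\le2$, and so $|f_{\sigma_i}|\le(6K)^{1/2}$ by Cauchy--Schwarz. Thus $U\subset\Omega$, provided $C_1\ge3$.

Take a Whitney decomposition of $\Omega$ into squares $Q$. We will show that
\begin{equation}\label{claim}
|U\cap Q|\lesssim\alpha^{-4}|Q|
\end{equation}
for each of them. Together with \eqref{Omega} and the choice of $K$, this proves the lemma.

Fix $Q$, with center $x_Q$ and side $\rho$, and let $w(x)=w_3((x-x_Q)/\rho)$. Some point within distance $O(\rho)$ of $x_Q$ lies outside $\Omega$, and $\mathcal MG\le2$ at that point. Summing over dyadic annuli gives
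\begin{equation}\label{avg}
\int Gw\lesssim|Q|.
\end{equation}
Fix a Schwartz function $\Phi$ with $\widehat\Phi=1$ on $\{|\xi|\le5\}$, and let $\Phi_\rho=\rho^{-2}\Phi(\cdot/\rho)$. Since $w(x)\lesssim w(y)(1+|x-y|/\rho)^3$, every bounded function $F$ satisfies
\begin{equation}\label{conv}
(|F|*|\Phi_\rho|)(x)\lesssim\frac1{w(x)|Q|}\int|F|w,\qquad x\in\R^2.
\end{equation}

\medskip
\emph{Step 3: short blocks.} Call $\tau$ \emph{short} if $|J_\tau|\le1/\rho$, and \emph{long} otherwise. If $\tau$ is short, the spectrum of $f_\tau$ has diameter at most $1/\rho$. Then $|f_\tau|\le|f_\tau|*|\Phi_\rho|$, and hence $|f_\tau|^2\lesssim|f_\tau|^2*|\Phi_\rho|$. By Cauchy--Schwarz, \eqref{conv} and \eqref{avg},
$$
\sum_{\tau\text{ short}}|f_\tau|\lesssim K^{1/2}(G*|\Phi_\rho|)^{1/2}\lesssim K^{1/2}=\alpha/C_1\qquad\text{on }Q.
$$
We now fix $C_1\ge3$ so large that this sum is at most $\alpha/2$.

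\medskip
\emph{Step 4: long blocks.} Let $\sigma_i'$ be the union of the long blocks in $\mathcal T_i$, and write $F_i=f_{\sigma_i'}$ and $h_i=h_{\sigma_i'}$. By Step 3,
\begin{equation}\label{large}
|F_1|,|F_2|>\alpha/2\qquad\text{on }U\cap Q.
\end{equation}
Suppose two long blocks $\tau,\tau'\in\mathcal T_i$ have a third long block between them. Then $|u+v|>1/\rho$ on the spectrum of $f_\tau\overline{f_{\tau'}}$, while $|u+v|<1/\rho$ on the spectrum of $w$. So $\int f_\tau\overline{f_{\tau'}}w=0$. It follows that $\int|F_i|^2w\le3\int Gw$. Since $|h_i|\le|F_i|^2+1$ by \eqref{h}, we obtain
\begin{equation}\label{hi}
\int|h_i|w\lesssim|Q|.
\end{equation}
By \eqref{h} and \eqref{hi},
$$
\int|F_1F_2|^2w^3\le\int(h_1+1)(h_2+1)w^3\le\int h_1h_2w^3+C|Q|.
$$
Fourier inversion gives
$$
\int h_1h_2w^3=\iint\widehat{h_1}(\zeta_1)\,\widehat{h_2}(\zeta_2)\,\widehat{w^3}(-\zeta_1-\zeta_2)\,d\zeta_1\,d\zeta_2.
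$$
The integrand vanishes unless $\zeta_i\in V_i\cup(-V_i)$ and $|\zeta_1+\zeta_2|\le3/(2\rho)$. A line in the first double cone and a line in the second make an angle of at least $\arctan(1/3)$. Hence $|\zeta_i|\le\sqrt{10}\,|\zeta_1+\zeta_2|<5/\rho$ for $i=1,2$. We may therefore replace each $h_i$ by $h_i*\Phi_\rho$ without changing the integral. By \eqref{conv} and \eqref{hi} we have $|h_i*\Phi_\rho|\lesssim w^{-1}$, so
$$
\Big|\int h_1h_2w^3\Big|\lesssim\int w\lesssim|Q|.
$$
Thus $\int_Q|F_1F_2|^2\lesssim|Q|$, and \eqref{claim} follows from \eqref{large}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weak}]
We prove $\alpha^6|\{|f|>\alpha\}|\le C_2A^2B$ by induction on $N$. For a single function, Chebyshev's inequality in $L^6$ gives this with constant $1$.

Apply Lemma \ref{blocks} to $\{1,\dots,N\}$ with $K=10^3$. Suppose $|f(x)|>\alpha$, and call a block $\tau$ \emph{significant} if $|f_\tau(x)|>\alpha/(6K)$. The other blocks contribute at most $\alpha/2$ to $|f(x)|$. If at most three blocks are significant, then $|f_\tau(x)|>\alpha/6$ for one of them.

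Otherwise there are significant blocks $\tau_1<\tau_2<\tau_3<\tau_4$. If $|S_{\tau_2}|\le|S_{\tau_3}|$, then $\tau_2<\tau_4$ is transversal, because $S_{\tau_3}$ lies between $S_{\tau_2}$ and $S_{\tau_4}$. If $|S_{\tau_2}|>|S_{\tau_3}|$, then $\tau_1<\tau_3$ is transversal for the same reason. There are $O(1)$ pairs of blocks, so Lemma \ref{bilinear} gives
$$
\alpha^6|\{|f|>\alpha\}|\le\sum_\tau\alpha^6|\{|f_\tau|>\alpha/6\}|+CA^2B.
$$
The singletons contribute at most $6^6A^2B$ to the sum. Every other block has $A_\tau\le A/K$, and so has fewer than $N$ elements. By induction these blocks contribute at most
$$
6^6C_2K^{-2}A^2\sum_\tau B_\tau\le\tfrac12C_2A^2B.
$$
The induction closes with $C_2=2(6^6+C)$.
\end{proof}

We record a consequence for later use. We have $|f|\le(NA)^{1/2}$ everywhere. Integrate the distribution function of $f$, using the bound $\alpha^{-2}B$ for $\alpha\le A^{1/2}$ and Proposition \ref{weak} for larger $\alpha$. This gives
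\begin{equation}\label{strong}
\|f\|_6^6\lesssim A^2B\log(2N).
\end{equation}

\section{Proof of Theorem \ref{main}}

To apply Proposition \ref{weak} we must split each $f_n$ according to its size. We cannot afford to enlarge the spectrum, because a fixed dilate of one parallelogram may contain arbitrarily many of the others. We use the following theorem of Kislyakov and Xu \cite[Theorem 3]{KX}, which says that $(H^2(\T^2),H^\infty(\T^2))$ is $K$-closed in $(L^2(\T^2),L^\infty(\T^2))$. Here $H^q(\T^2)$ consists of the functions in $L^q(\T^2)$ whose Fourier coefficients vanish outside $[0,\infty)^2$.

\begin{theorem}[Kislyakov--Xu]\label{KX}
If $F\in H^2(\T^2)$ and $F=u+v$ with $u\in L^2(\T^2)$ and $v\in L^\infty(\T^2)$, then there is $v'\in H^\infty(\T^2)$ with $\|v'\|_\infty\lesssim\|v\|_\infty$ and $\|F-v'\|_2\lesssim\|u\|_2$.
\end{theorem}

\begin{lemma}\label{trunc}
Let $f$ be a Schwartz function with spectrum in a nondegenerate parallelogram $P$, and let $\lambda>0$. There is $f^\lambda\in L^2(\R^2)$ with spectrum in $P$ such that
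$$
\|f^\lambda\|_\infty\lesssim\lambda,\qquad\|f-f^\lambda\|_2^2\lesssim\int_{|f|>\lambda}|f|^2.
$$
\end{lemma}

\begin{proof}
After a modulation and a linear change of variables, $P=[0,1]^2$. Put $\beta=\|f\one_{|f|>\lambda}\|_2$. Fix $m\in C_c^\infty((-1,2/3))$ with $m(s)+m(1-s)=1$ on $[0,1]$. Using this partition of unity in both frequency variables, we split $f$ into four pieces, one for each corner of $P$. By symmetry it suffices to approximate the piece $F$ given by $\widehat F(\xi)=m(\xi_1)m(\xi_2)\widehat f(\xi)$. It is a Schwartz function with spectrum in $[0,2/3]^2$. Applying the multiplier to $f\one_{|f|>\lambda}$ and $f\one_{|f|\le\lambda}$ separately, we get
$$
F=u+v,\qquad\|u\|_2\lesssim\beta,\qquad\|v\|_\infty\lesssim\lambda.
$$

For large $L$ let $F_L(x)=\sum_{k\in\Z^2}F(x+Lk)$. By Poisson summation, the frequencies of $F_L$ lie in $[0,\infty)^2$. On $Q_L=[-L/2,L/2]^2$ we have $F_L=(u+F_L-F)+v$, and $\|F_L-F\|_{L^2(Q_L)}\to0$ as $L\to\infty$. Theorem \ref{KX}, rescaled to period $L$, gives a periodic function $v_L$ with spectrum in $[0,\infty)^2$ such that
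$$
\|v_L\|_\infty\lesssim\lambda,\qquad\|F-v_L\|_{L^2(Q_L)}\lesssim\beta+o(1).
$$
Let $v'$ be a weak-$*$ limit of $v_L$ in $L^\infty(\R^2)$ along a sequence $L\to\infty$. Then $v'$ has spectrum in $[0,\infty)^2$ and $\|v'\|_\infty\lesssim\lambda$. Testing against compactly supported functions shows that $\|F-v'\|_2\lesssim\beta$.

Finally, apply to $v'$ a fixed smooth multiplier which equals $1$ on $[0,2/3]^2$ and is supported in $[-1,1]^2$. This operator fixes $F$ and is bounded on $L^2$ and $L^\infty$. So both estimates persist, and the resulting function has spectrum in $[0,1]^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $P_{I_n}$ is a segment, then $|f_n|$ is constant in one direction, so $f_n=0$. Otherwise $f_n$ is an $L^p$ limit of Schwartz functions with spectrum in $P_{I_n}$. To see this, contract the spectrum slightly toward the center of $P_{I_n}$, and multiply by a slowly varying Schwartz function with compact spectrum. We may thus assume that the $f_n$ are nonzero Schwartz functions. Put $f=\sum f_n$ and $a_n=\|f_n\|_p$, and normalize so that $\sum a_n^2=1$.

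Suppose first that $p\ge4$. For $j\in\Z$, use Lemma \ref{trunc} to define
$$
f_{n,j}=f_n^{2^{j+1}a_n}-f_n^{2^ja_n},\qquad F_j=\sum_nf_{n,j}.
$$
The lemma shows that $f_n^\lambda=f_n$ for large $\lambda$, and that $f_n^\lambda\to0$ uniformly as $\lambda\to0$. So $F_j=0$ for large $j$, and $f=\sum_jF_j$ pointwise. Each $f_{n,j}$ has spectrum in $P_{I_n}$, and
$$
\sum_n\|f_{n,j}\|_\infty^2\lesssim4^j,\qquad B_j:=\sum_n\|f_{n,j}\|_2^2\lesssim\sum_n\int_{|f_n|>2^ja_n}|f_n|^2.
$$
Summing a geometric series under the integral gives
\begin{equation}\label{Bj}
\sum_j2^{j(p-2)}B_j\lesssim\sum_na_n^{2-p}\|f_n\|_p^p=1.
\end{equation}

For $k\in\Z$ let $U_{j,k}=\{2^{j+k}<|F_j|\le2^{j+k+1}\}$. By Chebyshev's inequality and Proposition \ref{weak},
$$
|U_{j,k}|\lesssim4^{-j}B_j\min\{2^{-2k},2^{-6k}\}.
$$
Since $|F_j|\lesssim2^jN^{1/2}$, the set $U_{j,k}$ is empty unless $k\le\frac12\log_2N+C$. A sum of distinct powers of $2$ is at most twice its largest term. So for each $k$, by \eqref{Bj},
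\begin{align*}
\Big\|\sum_j2^{j+k}\one_{U_{j,k}}\Big\|_p&\le2\Big(\sum_j2^{(j+k)p}|U_{j,k}|\Big)^{1/p}\\
&\lesssim\min\{2^{k(1-\frac2p)},2^{k(1-\frac6p)}\}.
\end{align*}
Summing over $k$, we conclude that
$$
\|f\|_p\lesssim\sum_{k\le0}2^{k/2}+\sum_{0<k\le\frac12\log_2N+C}2^{2k(\frac12-\frac3p)}\lesssim D_p(N).
$$

Now let $2\le p\le4$, and let $\Pi_n$ be the Fourier projection onto $P_{I_n}$. By affine invariance, its norm on $L^4$ equals that of the projection onto a square. The map $(g_n)\mapsto\sum\Pi_ng_n$ is bounded from $\ell^2(L^2)$ to $L^2$ by Plancherel. It is bounded from $\ell^2(L^4)$ to $L^4$ by the case just proved, since $D_4(N)\lesssim1$. Both bounds are absolute, and complex interpolation finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
For $M<n\le N-M$ let $I_n^*=I_{n-M}\cup\dots\cup I_{n+M}$. We claim that
\begin{equation}\label{incl}
\gamma(I_n)+[-\delta_1,\delta_1]\times[-\delta_2,\delta_2]\subset P_{I_n^*}.
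\end{equation}
Write $I_n^*=[a,b]$ and $S_{I_n^*}=[s_-,s_+]$. By \eqref{cond}, $s_-<s_+$. Put $\ell_-(u,v)=v-s_-u$ and $\ell_+(u,v)=s_+u-v$. Then
$$
P_{I_n^*}=\{\zeta:\ \ell_\pm(\gamma(a))\le\ell_\pm(\zeta)\le\ell_\pm(\gamma(b))\text{ for both signs}\}.
$$
On $[a,b]$ the functions $\ell_\pm\circ\gamma$ are nondecreasing, with derivatives $|\varphi'-s_\pm|$. So it is enough to show that
$$
\int_J|\varphi'-s_\pm|\ge\delta_2+\delta_1|s_\pm|
$$
when $J$ is the union of the $M$ intervals on either side of $I_n$. Let $s=\max S_J$. The integral $\int_J(s-\varphi')$ is the largest vertical distance over $J$ between the chord and the tangent at the right end. The arc lies between these lines, so the integral is at least $\kappa(J)$. By \eqref{cond},
\begin{align*}
\int_J(s_+-\varphi')&\ge(s_+-s)|J|+\kappa(J)\\
&\ge\delta_1(s_+-s)+\delta_2+\delta_1|s|\ge\delta_2+\delta_1|s_+|.
\end{align*}
The argument for $s_-$ is the same, with $s=\min S_J$ and the tangent at the left end. This proves \eqref{incl}.

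Divide the indices $M<n\le N-M$ into residue classes modulo $2M+1$, and let every other index form a class by itself. There are at most $4M+1$ classes. Within a residue class the intervals $I_n^*$ have disjoint interiors, so Theorem \ref{main} applies by \eqref{incl}. The triangle inequality and Cauchy--Schwarz over the classes give the first estimate.

For the second, let
\begin{equation}\label{psi}
\psi_R(x)=w_{200/p}\Big(\frac{x_1-c_1}{R_1},\frac{x_2-c_2}{R_2}\Big).
\end{equation}
Then $\psi_R\approx\omega_R^{1/p}$, and $\psi_R$ has spectrum in $[-\delta_1,\delta_1]\times[-\delta_2,\delta_2]$. Apply the first estimate to $f_n=\psi_RE_{I_n}g$.
\end{proof}

To verify \eqref{cond} we measure the distance between arc and chord at the midpoint of $J$. If $\varphi$ is $C^2$ in the interior of $J$, this gives
\begin{equation}\label{kappa}
\kappa(J)\ge\frac12\int_J\dist(t,\partial J)\,\varphi''(t)\,dt.
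\end{equation}

\begin{proof}[Proof of Theorem \ref{model}]
Take $\delta_1=\delta$ and $\delta_2=\delta^{r/2}$. Let $J\subset[0,1]$ have length $M\delta^{1/2}$ and right endpoint $d$, so that $\delta^{1/2}\le d\le1$. Integrating over the right half of $J$ in \eqref{kappa} gives $\kappa(J)\gtrsim_\nu M^2\delta d^{\nu-1}$. On the other hand,
$$
\delta_2\le\delta d^{\nu-1},\qquad\delta_1\max_{s\in S_J}|s|\le(1+\nu)\delta d^{\nu-1}.
$$
So \eqref{cond} holds for some $M$ depending only on $\nu$, and Corollary \ref{local} applies. The estimate in $L^p(\R^2)$ follows by monotone convergence as $R_1,R_2\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{general}]
Enlarging $Z$ preserves \eqref{type}. So we may assume that $0,1\in Z$, and that between any two consecutive points of $Z$ one of $|\varphi_1'|,|\varphi_2'|$ is bounded below. There are $O_\gamma(1)$ intervals $\Delta$ with a point of $Z$ in their interior. By the triangle inequality, it suffices to decouple the intervals $\Delta$ lying between two fixed consecutive points of $Z$.

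Interchanging and reflecting the coordinates preserves the class of squares and their weights. After doing so, the substitution $s=\varphi_1(t)$ is bi-Lipschitz and turns this part of the curve into the graph of a convex Lipschitz function $\varphi$ on an interval $I$. By \eqref{type},
$$
\varphi''(s)=\frac{|\varphi_1'\varphi_2''-\varphi_2'\varphi_1''|(t)}{|\varphi_1'(t)|^3}\gtrsim_\gamma\dist(s,\partial I)^{r-2}.
$$
Let $J$ be the image of $M$ consecutive intervals $\Delta$. Then $|J|\gtrsim_\gamma M\delta^{1/2}$, and \eqref{kappa} gives $\kappa(J)\gtrsim_\gamma|J|^r\gtrsim_\gamma M^r\delta^{r/2}$. So \eqref{cond} holds with $\delta_1=\delta_2=\delta^{r/2}$ and with $M$ depending only on $\gamma$. Now apply Corollary \ref{local}, absorbing the Jacobian into $g$.
\end{proof}

\begin{remark}\label{rect}
Hypothesis (1) of \cite[Theorem 1.3]{BGLSX}, on the order of vanishing, gives \eqref{type} with $r+\ep$ in place of $r$ for every $\ep>0$. Corollary \ref{general} then applies on squares of side $\delta^{-(r+\ep)/2}$. On squares of side $\delta^{-r/2}$, the same proof with $M\approx_{\gamma,\ep}\delta^{-\ep}$ gives the bound $C_{\gamma,\ep}\delta^{-\ep}$ for $2\le p\le6$. The H\"older hypothesis (2) of that theorem is not used.

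That theorem is stated on axis-parallel rectangles of size $\delta^{-1}\times\delta^{-r/2}$. These require a condition on the slope at the flat points, such as \eqref{cond}. Indeed, take $\gamma(t)=(t,t+t^3)$, $\delta=k^{-6}$ with $k$ an integer, and $g=\one_{[0,\delta^{1/3}]}$. Let $R$ be centered at $0$, of size $\delta^{-1}\times\delta^{-3/2}$, and write $y=x_1+x_2$. Then $|E_{[0,1]}g|\gtrsim\delta^{1/3}$ when $\delta^{1/3}|y|$ and $\delta|x_2|$ are small. Integration by parts gives
$$
|E_\Delta g|\lesssim(1+\delta|x_1|)\min\{\delta^{1/2},|y|^{-1}\}+\delta.
$$
For $2<p\le6$ it follows that
$$
\|E_{[0,1]}g\|_{L^p(\omega_R)}^p\gtrsim\delta^{\frac{p-1}3-1},\qquad\|E_\Delta g\|_{L^p(\omega_R)}^p\lesssim\delta^{\frac{p-1}2-1}.
$$
Only $k$ intervals contribute, so \eqref{dec} forces the power loss $\mathcal K\gtrsim k^{\frac12-\frac1p}$.
\end{remark}

We end with the estimate for exponential sums. Part (a) replaces the factor $N^\ep$ in \cite[Theorem 3.3]{BGLSX}, and part (b) the one in \cite[Theorem 1.1]{CDW1}. Both are sharp for the points $(n/N,n^2/N^2)$ with $a_n=1$, by \cite{B93}.

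\begin{theorem}\label{discrete}
In each of the following two cases, all $a_1,\dots,a_N\in\mathbb C$ satisfy
$$
\Bigg(\frac1{|R|}\int\Big|\sum_{n=1}^Na_ne(x\cdot\xi_n)\Big|^6\omega_R(x)\,dx\Bigg)^{1/6}\le C(\log2N)^{1/6}\Big(\sum_{n=1}^N|a_n|^2\Big)^{1/2}.
$$
\begin{enumerate}
\item[(a)] The curve $\gamma$ is as in Corollary \ref{general}, $\xi_n=\gamma(t_n)$ with $\frac{n-1}N<t_n\le\frac nN$, and $R$ is a square of side at least $N^r$. Here $C$ depends only on $\gamma$.
\item[(b)] The $\xi_n$ are arbitrary distinct points on the graph of a strictly convex function, and $R$ is a square which is large enough in terms of the graph and the points. Here $C$ is absolute.
\end{enumerate}
In particular, in case (b) the equation
$$
\xi_{n_1}+\xi_{n_2}+\xi_{n_3}=\xi_{n_4}+\xi_{n_5}+\xi_{n_6}
$$
has at most $CN^3\log(2N)$ solutions, with $C$ absolute.
\end{theorem}

\begin{proof}
Let $\psi_R$ be as in \eqref{psi} with $p=6$, and put $f_n(x)=a_ne(x\cdot\xi_n)\psi_R(x)$. Then $\|f_n\|_\infty\lesssim|a_n|$ and $\|f_n\|_2^2\lesssim|a_n|^2|R|$. So \eqref{strong} gives the required estimate for any subfamily whose spectra lie in the tangent parallelograms of intervals with disjoint interiors. For a single function the estimate is trivial.

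In case (a), take $\delta=N^{-2}$. The proof of Corollary \ref{general} and the inclusion \eqref{incl} divide the $f_n$ into $O_\gamma(1)$ such subfamilies and single functions. The triangle inequality finishes this case.

In case (b), write $\xi_n=(t_n,\varphi(t_n))$ with $t_1<\dots<t_N$, and treat $f_1$ and $f_N$ separately. For $1<n<N$ choose disjoint compact intervals $I_n\subset(t_1,t_N)$ with $t_n$ in the interior of $I_n$. The function $\varphi$ is Lipschitz on the convex hull of these intervals. By strict convexity, $\xi_n$ is an interior point of $P_{I_n}$. So $f_n$ has spectrum in $P_{I_n}$ once $R$ is large enough, and \eqref{strong} applies.

For the last assertion take $a_n=1$. We have $\omega_R\gtrsim1$ on $R$, and as $R$ grows, the mean of $|\sum e(x\cdot\xi_n)|^6$ over $R$ tends to the number of solutions.
\end{proof}

\end{document}
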